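\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tM}{\widetilde M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Rigidity of Horospheres at a Single Point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M^n,g)$ be a closed manifold of negative curvature, with $n\ge3$. We prove that $M$ is locally symmetric if and only if, at one point of $M$, the jets of the horospheres through that point satisfy a non-trivial smooth relation. No pinching is assumed. As a corollary, $M$ is locally symmetric if the horospheres through one point all have the same mean curvature there, or if a single horosphere is a Weingarten hypersurface or has constant scalar curvature. We also prove that the horospherical Radon transform of the universal cover is always injective on smooth functions of compact support, even if the centres of the horospheres are confined to an open set.
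\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian manifold of negative sectional curvature, with universal cover $\tM$. A unit vector $v\in S_x\tM$ determines a \emph{horosphere}, namely the limit of the spheres through $x$ whose centres go to infinity in the direction of $v$. Each horosphere is a smooth hypersurface, but in general its dependence on $v$ is only H\"older.

Let $\mathcal J^r_x$ be the manifold of $r$-jets at $x$ of cooriented hypersurfaces through $x$, and let $\mathcal H^r_x\subset\mathcal J^r_x$ be the set of jets of horospheres. We say that the horospheres \emph{satisfy a differential equation at $x$} if, for some $r$, there is a smooth function $\Phi$ on an open set $U\subset\mathcal J^r_x$ which vanishes on $\mathcal H^r_x\cap U$ and has non-zero Taylor series at some point of $\mathcal H^r_x\cap U$. The last requirement cannot be dropped, since every closed set is the zero set of a smooth function.

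Several particular equations are known to force local symmetry. The classical one is constant mean curvature, by the combined work of Foulon and Labourie \cite{FL}, Benoist, Foulon and Labourie \cite{BFL}, and Besson, Courtois and Gallot \cite{BCG}. Yue \cite{Y97} proved Green's conjecture that it suffices for the mean curvature to depend only on the base point. Higher hyperbolic rank gives a constant principal curvature, and for curvature bounded below by $-1$ it was shown to be rigid under $1/4$-pinching by Connell, Nguyen and Spatzier \cite{CNS}. Under strict $1/4$-pinching, Besson, Courtois and Hersonsky \cite{BCH} obtained rigidity from a holonomy condition on one horosphere. Each of these arguments is tailored to its hypothesis, and each hypothesis involves a dense set of points of $M$. We are interested in the general problem of deciding when horospheres satisfy any equation at all.\\

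Our main result is the following. Let $n=\dim M$.\\

\noindent\textbf{Theorem A.} \emph{Suppose $n\ge3$. The horospheres satisfy a differential equation at some point if and only if $(M,g)$ is locally symmetric.}\\

One direction is immediate, since in a symmetric space $\mathcal H^2_x$ is a smooth submanifold of positive codimension. For the other, the compactness of $M$ is essential. A negatively curved metric on $\R^n$ which is rotationally symmetric about $x$ has horospheres which are umbilic at $x$.\\

\noindent\textbf{Corollary B.} \emph{Suppose $n\ge3$. Then $(M,g)$ is locally symmetric in each of the following cases.}
\begin{enumerate}
\item \emph{For one point $x$ and one $k\in\{1,\dots,n-1\}$, the $k$th mean curvature at $x$ of the horospheres through $x$ is a $C^\infty$ function of the direction on a non-empty open subset of $S_x\tM$.}
\item \emph{The second fundamental form of one horosphere satisfies an equation $W=0$, where $W\not\equiv0$ is an $O(n-1)$-invariant real analytic function on the positive definite symmetric matrices.}
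\item \emph{One horosphere has constant scalar curvature.}
\end{enumerate}

Thus Green's hypothesis is needed at one point only. Case (2) covers constant Gauss--Kronecker curvature, a constant principal curvature and a repeated principal curvature, all without pinching.

The proof applies to non-local equations too. This extends Helgason's injectivity theorem \cite{He} from rank one symmetric spaces to every $\tM$ as above.\\

\noindent\textbf{Theorem C.} \emph{Suppose $n\ge3$, and let $O$ be a non-empty open subset of the ideal boundary of $\tM$. If $f\in C_c^\infty(\tM)$ has integral zero over every horosphere centred in $O$, then $f=0$.}\\

The proof goes as follows. A relation between jets of stable leaves produces a flow-invariant geometric structure which is smooth in the sense of Lusin (Section \ref{sec:sub}). Its formal symmetries form a transitive Lie algebra, which is of one of four types (Section \ref{sec:lie}). Each type is impossible or forces local symmetry (Sections \ref{sec:iso} and \ref{sec:proof}).

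The closest earlier work is OpenAI's proof of Katok's entropy conjecture \cite{OAI}. The scheme of passing from polynomial relations between jets of leaves to a formal symmetry algebra, and of returning to actual geometry by sampling truncated series along expanding leaves, appears there. In \cite{OAI} the entropy hypothesis supplies both the structure and a trace identity which drives the algebra. Neither is available to us, and we use no result from \cite{OAI}. The final case analysis uses ideas of Feres \cite{Fe}, Hamenst\"adt \cite{Ha}, and Merry and Paternain \cite{MP}. One compares an invariant $2$-form with the symplectic form by means of an endomorphism, and plays invariant subbundles against the topology and the North-South dynamics of the boundary sphere.

\section{Preliminaries on geodesic flows, polynomial sections and almost smooth sections}

Put $d=n-1\ge2$ and $\Gamma=\pi_1(M)$, and let $\partial\cong S^d$ be the ideal boundary. Let $\phi_t$ be the geodesic flow, $X$ its generator, $\lambda$ the contact form and $\pi$ the footpoint map. The space $\Sigma$ of oriented geodesics of $\tM$ is simply connected, and $\omega=d\lambda$ is a symplectic form on it. We write its points as $z=(\xi,\eta)$, where $\xi$ is the forward and $\eta$ the backward endpoint. Fixing $\xi$ or $\eta$ gives the stable and unstable leaves $L^s_\xi$ and $L^u_\eta$. They are smooth and Lagrangian, with tangent bundles $E^s$ and $E^u$, and they are exchanged by the flip $\iota$. Almost everywhere statements refer to the Liouville measure. It is ergodic, and on $\Sigma$ it is equivalent to a product of visual measures.

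We quote three results.

\begin{thm}\label{thm:quoted}
\begin{enumerate}
\item If $E^s$ and $E^u$ are $C^\infty$, then $M$ is locally symmetric \cite{BFL,BCG,Ru}.
\item If $\phi_t$ is uniformly quasiconformal on $E^s$ and $E^u$, then $M$ has constant curvature \cite{Y96,Sa}.
\item No $C^0$ foliation of $S^d$ with leaves of dimension strictly between $0$ and $d$ is invariant under a North-South dynamics \cite{Fo}.
\end{enumerate}
\end{thm}

Fix a small radius. For $v\in S\tM$ on the geodesic $z=(\xi,\eta)$, let $B_t(v)\subset L^u_\eta$ correspond to the ball of this radius about $\phi_tv$ in its unstable horosphere. These balls shrink to $z$ as $t\to\infty$ and exhaust $L^u_\eta$ as $t\to-\infty$. On a transversal at each $v$ choose Darboux coordinates $(x,y)$ in which $L^u_\eta=\{y=0\}$ and $L^s_\xi=\{x=0\}$. We do this measurably, equivariantly, and with uniform $C^k$ bounds for each $k$. The chart at $\phi_tv$ is a chart of $\Sigma$ about $z$, called the chart \emph{at time $t$}.

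There are constants $0<a<b$ such that for $t\ge0$ the inclusion $B_t(v)\to B_0(v)$, read in these charts, has all its derivatives $O(e^{-at})$, and contracts distances by a factor no smaller than a constant times $e^{-bt}$. The leaves are uniformly smooth and their jets are H\"older continuous; see \cite{HPS}. Everything below has a counterpart for stable leaves, with time reversed.

\subsection*{Polynomial sections}

A \emph{natural bundle} is a vector bundle over $\Sigma$ associated with an algebraic representation of a group of jets of symplectic maps. More generally, let $E$ be any $\Gamma$-equivariant vector bundle which, over $SM$ and together with the action of the flow, is uniformly smooth along weak unstable leaves. For a section $u$ along $L^u_\eta$, let $\|u\|_{k,t}$ be its $C^k$ norm on $B_t(v)$, measured at time $t$.

By the chain rule there is $\kappa$, depending only on $E$, such that for $t\ge0$ the fibre norms at times $0$ and $t$ differ by a factor at most $Ce^{\kappa t}$, and
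\begin{equation}\label{eq:LY}
\|u\|_{k,t}\le C_ke^{(\kappa-ka)t}\|u\|_{k,0}+C_{k,t}\|u\|_{k-1,0}.
\end{equation}
Moreover, if the $K$-jet of $u$ at $z$ vanishes and $k>K$, then
\begin{equation}\label{eq:flat}
\|u\|_{k,t}\le C_ke^{(\kappa-(K+1)a)t}\|u\|_{k,0}.
\end{equation}

\begin{defn}
A smooth section $P$ over $L^u_\eta$ belongs to $\cP_s(\eta)$ if, for every $k$, $\|P\|_{k,-t}=O(e^{st})$ as $t\to\infty$. It is \emph{polynomial} if it belongs to some $\cP_s(\eta)$.
\end{defn}

This depends only on the leaf. If $(K+1)a>\kappa+s$, then by \eqref{eq:flat} an element of $\cP_s(\eta)$ whose $K$-jet vanishes somewhere is zero. Hence $\cP_s(\eta)$ has finite dimension, and its non-zero elements vanish only on null sets. The next lemma is a linear substitute for non-stationary normal forms \cite{KS}.

\begin{lem}\label{lem:approx}
Let $s>0$ and let $k$ be large. There is an almost everywhere finite measurable function $C(v)$ such that for each $C^k$ section $u$ over $B_0(v)$ there is $P\in\cP_{s+1}(\eta)$ with
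\[
\|u-P\|_{k,t}\le C(v)e^{-st}\|u\|_{k,0}\qquad(t\ge0).
\]
\end{lem}

\begin{proof}
Take $k>K$ with $(K+1)a-\kappa>s+2$. By Oseledets' theorem the $K$-jet of $u$ at $z$ is a sum $j'+j''$, where $j'$ has norm $O(e^{(s+1)i})$ at time $-i$ and $j''$ has norm $O(e^{-si})$ at time $i\ge0$. Let $T_ij$ be the Taylor polynomial of a jet $j$ in the chart at time $i$. The differences $T_ij-T_{i+1}j$ satisfy \eqref{eq:flat}. Summing a geometric series, we see that $T_{-i}j'$ converges to some $P\in\cP_{s+1}(\eta)$ with jet $j'$. For integer $t$, now apply \eqref{eq:flat} to the bracketed terms of
\[
u-P=(u-P-T_0j'')+\sum_{0\le i<t}(T_ij''-T_{i+1}j'')+T_tj''.\qedhere
\]
\end{proof}

We shall also need to spread bounds from a few sample points to a whole leaf. For related propagation arguments see \cite{LP,OAI}.

\begin{lem}\label{lem:sample}
Let $\rho>0$, and let $u_j$ be smooth sections over $B_j(v)$, $j\ge0$, with $\|u_0\|_{k,0}\le C_k$ and $\|u_{j+1}-u_j\|_{k,j+1}\le C_k\rho^j$ for all $k$. Suppose that for each $\varepsilon>0$ we have $|u_j|\le C_\varepsilon\rho^j$ on an $\varepsilon$-dense subset of $B_j(v)$, norms and distances being measured at time $j$. Then $\|u_j\|_{k,j}\le C'_k\rho^j$, where $C'_k$ depends only on $\rho$ and the given constants.
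\end{lem}

\begin{proof}
We may assume $\kappa-ka<\log\rho$. Choose an integer $T$ for which the first coefficient in \eqref{eq:LY} is at most $\rho^T/4$. By the Arzel\`a--Ascoli theorem, given $\delta>0$ there is $\varepsilon$ such that $\|u\|_{k-1}$ is at most $\delta\|u\|_k$ plus a constant times the supremum of $|u|$ on any $\varepsilon$-dense set. For small $\delta$ we obtain $\|u_{j+T}\|_{k,j+T}\le\frac12\rho^T\|u_j\|_{k,j}+C\rho^j$, and the lemma follows.
\end{proof}

\subsection*{Almost smooth sections}

A measurable map is \emph{almost smooth} if, for every $k$, it agrees with $C^k$ maps outside sets of arbitrarily small measure. By \cite{LT} this holds if and only if it has approximate Taylor polynomials of all orders almost everywhere. We denote the resulting formal germ of $\sigma$ at $z$ by $\hat\sigma_z$. From now on \emph{invariant} means $\Gamma$-invariant on $\Sigma$, or equivalently flow-invariant on $SM$.

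\begin{lem}\label{lem:leaf}
Let $\sigma$ be an almost smooth invariant section or subbundle of a natural bundle. There is an invariant conull set $\partial_0\subset\partial$ such that, after modification on a null set, $\hat\sigma$ is defined at every point of the leaves $L^s_\xi$ and $L^u_\eta$ with $\xi,\eta\in\partial_0$, and along each of them it is the Taylor series of a smooth section or subbundle.
\end{lem}

We call these leaves \emph{good}.

\begin{proof}
Consider first an almost smooth invariant line subbundle $\ell\subset E$. Fix $s>\kappa$, and $k$ as in Lemma \ref{lem:approx}. Given $\delta>0$, take a $C^k$ section $u$ over $SM$ which is a unit vector in $\ell$ outside a set of measure $\delta^2$. Restricting $u$ to the strong unstable manifold of $\phi_{-t}v$ gives a section $u_t$ over $B_0(v)$.

For each $t$, and for $v$ outside a set of measure $O(\delta)$, two things hold. The number $C(\phi_{-t}v)$ is at most a constant depending on $\delta$. On all but a proportion $\delta$ of $B_0(v)$ we have $u_t\in\ell$ and $|u_t|\ge C^{-1}e^{-\kappa t}$. So for $v$ outside a set of measure $O(\delta)$ this happens along a sequence $t\to\infty$. Lemma \ref{lem:approx} approximates $u_t$ to within $O(e^{-st})$ by elements of $\cP_{s+1}(\eta)$. Normalize these and take a limit, and then take a further limit as $\delta\to0$. For almost every $v$ we obtain a non-zero $P\in\cP_{s+1}(\eta)$ which lies in $\ell$ almost everywhere on $B_0(v)$. As $P$ vanishes only on a null set, $\ell$ has a smooth version along the unstable leaf near almost every point.

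By the Pl\"ucker embedding the same is true of each jet of $\sigma$. Here a section $u$ is regarded as the line spanned by $(1,u)$. By recurrence of $\phi_{-t}v$ to sets where these neighbourhoods have a definite size, the smooth versions exist on almost every entire unstable leaf, and likewise on stable leaves. The relations between successive jets along a leaf hold almost everywhere, hence everywhere, so Borel's lemma applies.

It remains to make the two versions agree where good leaves cross. Work in a product box, with a fixed jet order. By Lusin's theorem almost every $\xi$ lies in one of countably many compact sets $A$ over which the stable version is jointly continuous, and in which all non-empty relatively open sets have positive measure. For almost every $\eta$ the versions agree at $(\xi,\eta)$ for almost every $\xi$, and therefore for every $\xi\in A$.
\end{proof}

A good weak stable leaf is dense in $SM$, so a compact part of it meets every unstable ball in an $\varepsilon$-dense set. This gives us sample points:
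\begin{equation}\label{eq:samples}
\parbox{0.86\textwidth}{each ball $B_t(v)$ in a good leaf has an $\varepsilon$-dense subset on which the $k$-jet of $\hat\sigma$ at time $t$ is bounded in terms of $\varepsilon$ and $k$ only.}
\end{equation}

\begin{lem}\label{lem:tensor}
An almost smooth invariant section $u$ of a natural bundle agrees almost everywhere with a smooth section. The same holds for connections on $T\Sigma$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:sample} with $u_j=u$ and $\rho=1$, for $v$ in a relatively compact open piece of a good weak unstable leaf. The vectors $\phi_jv$ are dense in $SM$, so we get uniform $C^k$ bounds on a dense family of unstable balls. By continuity along good stable leaves, the same bounds hold on all good unstable leaves. The same argument applies to good stable leaves. Thus $u$ has a continuous version which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves. Such a section is smooth by Journ\'e's lemma \cite{Jo}. Connections are sections of an affine subbundle of a natural bundle.
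\end{proof}

\section{Constructing the Invariant Subbundle}\label{sec:sub}

Let $J_K=J_K(\eta)$ be the manifold of $K$-jets, at points of $L^u_\eta$, of Lagrangian submanifolds transverse to $L^u_\eta$. In a chart, a point $\zeta=(c_0,\dots,c_K)$ of $J_K$ is the jet at $y=0$ of the Lagrangian
\[
L_\zeta=\{x=c_0+c_1y+\dots+c_Ky^K\},
\]
where $c_i$ is a symmetric $(i+1)$-tensor. The stable leaves define a H\"older section $Z_K:L^u_\eta\to J_K$ with $Z_K(z)=0$.

Give $c_i$ weight $i$. Under a change of chart preserving $\{y=0\}$, the new $c_i$ is a polynomial of weight at most $i$ in $c_1,\dots,c_i$, with coefficients smooth in $c_0$. Hence the functions on $J_K$ which are fibrewise polynomials of weight at most $m$ are the sections of a vector bundle, and Lemma \ref{lem:approx} applies to it. A \emph{relation} is a polynomial section $P$ of one of these bundles with $P\circ Z_K\equiv0$.

A \emph{point distribution} is a distribution $\delta$ on $J_K$ supported at $Z_K(z)$. Its \emph{exponent} is the exponential growth rate of its norm $|\delta|_t$ at time $t\to\infty$.

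\begin{prop}\label{prop:Y}
For almost every $v$ and every $K$ there is a germ of submanifold $Y_K\subset J_K$ at $Z_K(z)$, cut out by relations with independent differentials, with the following properties.
\begin{enumerate}
\item Let $\delta$ be a point distribution on $Y_K$ of exponent less than $\chi>0$, and let $s>0$. There are $k$ and $C$ such that for large $t$ and all smooth $F$ on a fixed neighbourhood of $Z_K(z)$ in $J_K$,
\begin{equation}\label{eq:dense}
|\delta(F)|\le Ce^{\chi t}\sup_{B_t(v)}|F\circ Z_K|+Ce^{-st}\|F\|_{C^k}.
\end{equation}
Here $k$ depends only on $K$, $\chi$, $s$ and the order of $\delta$.
\item For $r\le K$ the projection induces a formal submersion $Y_K\to Y_r$. Moreover $Y_0=L^u_\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
We first prove \eqref{eq:dense} for every $\delta$ which annihilates all relations. Since $Z_K$ is H\"older, we may replace $F$ by its Taylor polynomial of high degree in $c_1,\dots,c_K$. By Lemma \ref{lem:approx} with $s+\chi$ in place of $s$, we may then replace it by an element $P$ of a fixed finite dimensional space $\cP$ of polynomial sections. Both errors are absorbed by the last term of \eqref{eq:dense}.

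The dimension of $\{P\in\cP:P\circ Z_K=0\text{ on }B_0(v)\}$ is monotone along orbits, hence constant along almost every orbit. So $\sup_{B_t(v)}|P\circ Z_K|$ is a norm on $\cP$ modulo relations, and
\[
|\delta(P)|\le C'(\phi_tv)\,|\delta|_t\sup_{B_t(v)}|P\circ Z_K|
\]
with $C'$ finite and measurable. By Birkhoff's theorem each $t$ is followed within $o(t)$ by a time at which $C'$ is below a fixed bound. As the balls are nested, \eqref{eq:dense} follows.

Let $I_K$ be the ideal of Taylor series at $Z_K(z)$ of those smooth $F$ for which $F\circ Z_K$ vanishes to infinite order at $z$. By \eqref{eq:dense}, a point distribution annihilating the relations annihilates $I_K$. So the relations are dense in $I_K$.

The rank of the differentials of the relations at $Z_K(z)$ is almost everywhere constant. Let $Y_K$ be cut out by relations whose differentials form a basis of this span. At $Z_K(z')$, for almost every nearby $z'$ in the leaf, the differential of every relation $P$ vanishes on $TY_K$. So if $V$ is a vector field tangent to $Y_K$, then $(VP)\circ Z_K=0$ near $z$, by continuity. Hence $VI_K\subset I_K$. All elements of $I_K$ vanish at the origin, so they vanish to infinite order along $Y_K$. Thus $I_K$ is the formal ideal of $Y_K$, which proves (1).

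The rank of the projection $TY_K\to TJ_r$ at $Z_K(z')$ is also almost everywhere constant. So the larger minors lie in $I_K$, and the projection has formally constant rank on $Y_K$. A series on $J_r$ pulls back into $I_K$ exactly when it lies in $I_r$. Hence the formal image is $Y_r$. Clearly $I_0=0$.
\end{proof}

The dimension of $Y_K$ is almost everywhere constant. We say that \emph{the jets are free} if $Y_K=J_K$ for all $K$. Relations involve one unstable leaf at a time, so the point of the next result is the regularity across leaves.

\begin{prop}\label{prop:R}
If the jets are not free, there is an almost smooth invariant subbundle $R$ of a natural bundle whose fibres are not preserved by the full group of symplectic jets.
\end{prop}

\begin{proof}
Suppose $Y_r\ne J_r$. Let $\Lambda(z)$ be the manifold of $r$-jets at $z$ of Lagrangians through $z$. It is homogeneous under the jet group. By Proposition \ref{prop:Y}(2), the fibre $Y_r(z)=Y_r\cap\{c_0=0\}$ is a germ of a proper real algebraic submanifold of $\Lambda(z)$.

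Sending a Lagrangian jet to its ideal, and composing with the Pl\"ucker and Veronese maps, gives an equivariant embedding $e:\Lambda(z)\to\mathbb P(E_z)$. Here $E$ is a natural bundle, which we take to be spanned by the image. If the degree of the Veronese map is large, the span $R(z)$ of $e(Y_r(z))$ is a proper non-zero subspace. So it is not preserved by the jet group. Clearly $R$ is measurable and invariant. Let $m$ be such that $R(z)$ is spanned by the derivatives of order at most $m$ at $Z_r(z)$ of a local lift of $e|Y_r(z)$.

Fix $N$. We shall expand $R$ to order $N$ at almost every $z$. Put $l=N+m$ and $K_1=r+2l$. Let $\chi$ exceed the exponents of all point distributions of order at most $l$ on $J_{K_1}$, and take $K\ge K_1$ with $K-r\ge l+\chi/a$. Let $k$ be given by Proposition \ref{prop:Y} for $s=al$. Outside a set of small measure, the relations defining $Y_r$ have bounded weight, bounded $C^{k+2l}$ norm and uniformly independent fibre derivatives. Let $z$ be a typical density point of the remaining set, and let $z'$ be a point of that set at distance $\rho=e^{-at}$ from $z$.

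Let $F$ be one of the relations defining $Y_r$ at $z'$. For $\zeta\in J_K$ near $0$, let $F_K(\zeta)$ be the value of $F$ on the $r$-jet of $L_\zeta$ at its intersection with the unstable plaque of $z'$. A stable plaque through $B_t(v)$ meets this unstable plaque where $|y|=O(\rho)$, and $F$ vanishes on its jet there. By Taylor's formula,
\[
\sup_{B_t(v)}|F_K\circ Z_K|=O(\rho^{K-r}).
\]
A point distribution $\delta$ of order at most $l$ on $Y_{K_1}$ lifts to a point distribution $\tilde\delta$ of order at most $l$ on $Y_K$. The projection respects Oseledets decompositions, so we can choose $\tilde\delta$ of exponent less than $\chi$. Then \eqref{eq:dense} gives $\tilde\delta(F_K)=O(\rho^l)$.

Define $F_{K_1}$ in the same way. The difference between $F_K$ and the pullback of $F_{K_1}$ is $O((\rho+|\zeta|)^{2l})$ and is bounded in $C^{2l}$. So its $l$-jet at $0$ is $O(\rho^l)$. Hence $\delta(F_{K_1})=O(\rho^l)$ for all such $\delta$, and therefore
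\begin{equation}\label{eq:near}
|F_{K_1}(\zeta)|\le C(\rho+|\zeta|)^l\qquad(\zeta\in Y_{K_1}).
\end{equation}

Since $Y_{K_1}\to L^u_\eta$ is a submersion, the sets $\{\zeta\in Y_{K_1}:z'\in L_\zeta\}$ form a smooth family of submanifolds as $z'$ varies near $z$. Choose $\zeta(z',u)$ in them, smoothly in $(z',u)$ and with $\zeta(z,0)=0$. Let $j(z',u)\in\Lambda(z')$ be the jet of $L_{\zeta(z',u)}$. By Proposition \ref{prop:Y}(2) we can arrange that $u\mapsto j(z,u)$ formally parametrizes $Y_r(z)$.

By \eqref{eq:near}, for $z'$ in our set, $j(z',u)$ is within $C(\rho+|u|)^l$ of $Y_r(z')$. So a smooth lift of $e(j(z',u))$ is that close to $R(z')$. Its $u$-derivatives of order at most $m$ at $u=0$ are then within $O(\rho^N)$ of $R(z')$. These derivatives are smooth functions of $z'$, and they span $R(z)$ when $z'=z$. As $R$ has constant rank, $R(z')$ is within $O(\rho^N)$ of a smooth subbundle. Since $N$ is arbitrary, $R$ is almost smooth.
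\end{proof}

\section{Formal Symmetries}\label{sec:lie}

Throughout this section we suppose that the jets are not free, and we put $\sigma=R\oplus\iota^*R$. Let $\fg_z$ be the Lie algebra, under the Poisson bracket, of formal functions at $z$ whose Hamiltonian vector fields preserve $\hat\sigma_z$. It is closed, and by Proposition \ref{prop:R} it is a proper subalgebra. Let $\fh_z$ consist of its elements with a critical point at $z$. Let $G_z$ be the group of formal symplectic maps fixing $z$ and $\hat\sigma_z$. The next lemma follows the argument of Gromov's open-dense orbit theorem \cite{Gr}.

\begin{lem}\label{lem:hom}
For $z$ in a conull set the germs $\hat\sigma_z$ are all symplectically equivalent, and the following hold.
\begin{enumerate}
\item $\fg_z$ is transitive, that is, its vector fields span $T_z\Sigma$.
\item Some element of $\fh_z$ has invertible linear part.
\item Let $\hat\tau$ be a formal section or subbundle of a natural bundle, preserved by $\fg_z$ and $G_z$. Its transports by the equivalences are the formal germs of an almost smooth invariant section or subbundle.
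\end{enumerate}
\end{lem}

\begin{proof}
Orbits of real algebraic groups are locally closed. So by ergodicity the jet $j^k\sigma(z)$ lies almost everywhere in a single orbit of the jet group. In any fixed jet group, the images of the stabilizers of $j^k\sigma(z)$ form a decreasing sequence of Lie groups with finitely many components, and so they stabilize. We may therefore pass to inverse limits. This gives formal equivalences, and shows that the stable images are the images of $G_z$, with Lie algebras the images of $\fh_z$.

In a Darboux chart the approximate derivative of $j^k\sigma$ in a direction $w$ is tangent to the orbit. This says that some Hamiltonian field with value $w$ at $z$ preserves $\hat\sigma_z$ to order $k$. An inverse limit of affine spaces gives (1).

For (2), choose the linear parts of the equivalences measurably. They are continuous on a compact subset of $SM$ of positive measure. A long orbit segment with very close endpoints in this set gives, by the cone criterion, an element of $G_z$ with hyperbolic linear part. The linear image of $G_z$ has finite index in an algebraic group. So its Lie algebra contains the logarithm of the positive semisimple part of this element, which is invertible.

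In (3), each jet of the transport of $\hat\tau$ is an equivariant, hence smooth, function of some $j^k\sigma(z)$. So it is almost smooth. Its approximate derivative in a direction $w$ is computed from an element of $\fg_z$ with value $w$. This element preserves $\hat\tau$, so the approximate and formal derivatives agree.
\end{proof}

We now fix $z$ and drop it from the notation. By transitivity, a $\fg$-invariant module of formal sections is a subbundle, and a $\fg$-invariant tensor which vanishes at the origin is zero. The use of characteristics in the next proof goes back to Guillemin \cite{Gu}.

\begin{prop}\label{prop:four}
Either $\fg$ preserves a formal object of one of the kinds
\begin{enumerate}
\item[(a)] a non-zero isotropic distribution $D$ whose symplectic orthogonal $D^\perp$ is integrable;
\item[(b)] an unordered splitting of $T\Sigma\otimes\C$, stable under conjugation, into at least two mutually orthogonal symplectic subbundles, each of which is integrable and has integrable orthogonal;
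\item[(c)] a flat torsion-free symplectic connection;
\end{enumerate}
or else
\begin{enumerate}
\item[(d)] $\fg=\R\oplus\mathfrak s$, with $\mathfrak s$ semisimple and finite dimensional.
\end{enumerate}
The objects in \textup{(a)--(c)} are canonically determined by $\fg$ and $\pm\omega$.
\end{prop}

\begin{proof}
Suppose first that $\dim\fg<\infty$. If $\fg/\R$ is semisimple we have (d). Otherwise let $\mathfrak i/\R$ be the last non-zero term of the derived series of its radical, so that $\{\mathfrak i,\mathfrak i\}\subset\R$. If the centre of $\mathfrak i$ is larger than $\R$, its Hamiltonian fields span a distribution as in (a). If not, $\mathfrak i/\R$ has a basis forming part of a Darboux coordinate system. Their Hamiltonian fields span a symplectic subbundle. We get (b) if it is proper, and (c) otherwise.

Now suppose $\dim\fg=\infty$, and complexify. Let $V$ be the tangent space at the origin, and let $\gr\fg\subset S(V^*)$ be the space of leading terms. By transitivity it is closed under differentiation. So its annihilator is a homogeneous ideal $\mathfrak a\subset S(V)$, with zero set
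\[
\Xi=\{\ell\in V^*:\ell^k\in\gr\fg\text{ for all }k\}\ne\{0\}.
\]
Let $\Xi_i$ be the irreducible components of $\Xi$, and $N_i$ their linear spans.

We claim that $N_i$ is the fibre of an integrable $\fg$-invariant subbundle of the cotangent bundle. Let $\mathcal O$ be the ring of formal functions, and let $\mathcal L$ be the left ideal of differential operators over $\mathcal O$ which kill $\fg$. The $k$-jets of elements of $\fg$ generate a subbundle of the jet bundle, so the symbol ideal $\gr\mathcal L$ has fibre $\mathfrak a$. Transporting by formal flows of $\fg$ identifies $\gr\mathcal L$ with $\mathcal O\otimes\mathfrak a$. Gabber's theorem \cite{Ga} says that for a left ideal in a filtered $\mathbb Q$-algebra with commutative Noetherian graded ring, the radical of the graded ideal is closed under the Poisson bracket. The same then holds for each of its minimal primes. Taking their elements of degree one proves the claim.

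If $\ell\in\Xi$ then $\ell^2\in\gr\fg$, so the linear part of $\fh$ contains $m\mapsto\{\ell,m\}\ell$. The corresponding transvections preserve each $\Xi_i$. Suppose the bracket is not identically zero on $\Xi_j\times\Xi_i$. For generic $\ell\in\Xi_j$ and $m\in\Xi_i$ we get $m+\C\ell\subset\Xi_i$. Hence $\ell\in\Xi_i$, so $i=j$, and $\Xi_i$ contains its chords. Thus distinct $N_i$ are orthogonal, and each $N_i$ is isotropic or equal to $\Xi_i$.

Let $C_i$ be the distribution annihilated by $N_i$. We claim that its first integrals are closed under the Poisson bracket. This is clear if $N_i$ is isotropic. Otherwise consider the $\fh$-invariant tensor
\[
\theta(w)(dq,dq')=w\{q,q'\},\qquad w\in C_i,\quad dq,dq'\in N_i.
\]
The transvections along $\ell\in N_i$ act trivially on $C_i$, so they preserve the $2$-form $\theta(w)$. This gives $\theta(w)(\ell,\cdot)\wedge\{\ell,\cdot\}=0$ on $N_i$ for all $\ell$, so $\theta(w)$ is a multiple of the bracket. The factor is an $\fh$-invariant linear form in $w$, and it vanishes by Lemma \ref{lem:hom}(2). This proves the claim.

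It follows that $C_i^\perp$ and $C_i+C_i^\perp$ are integrable. The distribution $D=\sum_i(C_i\cap C_i^\perp)$ is real and isotropic, and $D^\perp=\bigcap_i(C_i+C_i^\perp)$. If $D\ne0$ we have (a). If $D=0$, the $C_i^\perp$ together with $\bigcap_iC_i$ form an orthogonal symplectic splitting with the integrability required in (b). If it had only one non-zero summand we would have $\Xi=V^*$, and $\fg$ would not be proper.
\end{proof}

\section{Isotropic Distributions}\label{sec:iso}

Cases (b), (c) and (d) are described by tensors and connections, so Lemma \ref{lem:tensor} applies to them. Case (a) is not, and it needs a separate argument.

\begin{thm}\label{thm:iso}
Let $D$ be an almost smooth invariant isotropic distribution such that $\hat D^\perp$ is integrable. Then $D\subset E^s$ almost everywhere or $D\subset E^u$ almost everywhere.
\end{thm}

By Oseledets' theorem $D=D^s\oplus D^u$, with $D^s\subset E^s$ and $D^u\subset E^u$ of constant ranks $k_s$ and $k_u$. By semicontinuity this holds at every point of a good leaf. We suppose for contradiction that $k_s,k_u>0$.

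On a good leaf, $D$ and $D^\perp$ cut out smooth foliations. By recurrence we may shrink $\partial_0$ so that two further properties hold.
\begin{itemize}
\item For each good unstable leaf and each $k$, the $k$-jets of $\hat D$ on $B_{-j}(v)$, at time $-j$, are bounded along a sequence $j\to\infty$.
\item Each compact subset of a good leaf lies in a single product chart for these foliations. In particular no leaf of $D^s$ in a good stable leaf is relatively compact.
\end{itemize}

By Fubini's theorem we can choose $z=(\xi,\eta)$ and $z'=(\xi',\eta)$ on the same leaf of $D^u$, with $\xi\ne\xi'$ and $\xi,\xi',\eta\in\partial_0$, such that good unstable leaves meet the $D^s$-leaf of $z$ in a dense set. Let $T(\eta')$ be the symplectic area of a rectangle with sides in leaves and corners $z$, $z'$, $(\xi',\eta')$, $(\xi,\eta')$. This is the usual cross ratio, and $|T(\eta')|\to\infty$ as $\eta'$ tends to $\xi$ or $\xi'$. So $\{T=0\}$ is a compact subset of $\partial\setminus\{\xi,\xi'\}$. We shall show that it contains the backward endpoints of the entire $D^s$-leaf of $z'$, which is a contradiction.

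Put $L=L^s_\xi$. Choose a relatively compact open box $B$ in a product chart of $L$, containing all $(\xi,\eta')$ with $T(\eta')=0$. Near $\overline B$ we have a submersion $h=(q,q')$ to $\R^{d-k_s}$ whose fibres are the plaques of $D^s$. Here $q$ has $k_u$ components, and its fibres are the plaques of $D^\perp\cap TL$.

Suppose for a moment that $D$ is smooth. Extend $q$ to first integrals of $D^\perp$, and $q'$ to first integrals of $D$. For small $p\in\R^{k_u}$ let $L_p$ be the image of $L$ under the time-one Hamiltonian flow of $p\cdot q$. First integrals of $D^\perp$ Poisson commute, and their flows are tangent to $D$. So $L_p$ and $h|L_p$ do not depend on the extensions. Put $\cM=\{(m,p):m\in L_p\}$, and let $\mu:\cM\to\Sigma$ be the projection. With a suitable sign convention,
\begin{equation}\label{eq:ids}
\mu^*\omega=\sum_i dp_i\wedge dq_i,\qquad \mu^*\theta\wedge dh_1\wedge\dots\wedge dh_{d-k_s}=0
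\end{equation}
for every $1$-form $\theta$ annihilating $D$. In our situation all of this makes sense as a formal power series in $p$, using $\hat D$ along $L$. The next lemma realizes the series. Call a point of $\cM$ \emph{good} if its image lies on a good unstable leaf.

\begin{lem}\label{lem:real}
There is a $C^3$ family of discs $L_p$, $p\in\R^{k_u}$, with $L_0=B$, and a $C^3$ extension of $h$ to $\cM=\{(m,p):m\in L_p\}$, with the following properties.
\begin{enumerate}
\item Each $L_p$ is transverse to $E^u$. Unstable holonomy is a homeomorphism $B\to L_p$ which preserves $h$.
\item The first identity in \eqref{eq:ids} holds on $\cM$.
\item At each good point, the form in the second identity vanishes together with its first derivatives, whenever the Taylor series of $\theta$ annihilates $\hat D$ there.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $v$ on $z$, and identify $L$ with the stable horosphere $H_j$ of $\phi_{-j}v$. Geodesics crossing $H_j$ almost orthogonally are parametrized by a disc bundle in $T^*H_j$. We call this chart $j$. The transition from chart $j$ to chart $j+1$ is uniformly smooth. It induces the identity on $L$ and on its normal bundle $T^*L$. In chart $j$ the formal family $(L_p,h)$ is the graph of a series $\sum_\alpha g_{j,\alpha}p^\alpha$, where $g_{j,\alpha}$ consists of a $1$-form and a vector-valued function near $\overline B$. We claim that, in the metric of $H_j$,
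\begin{equation}\label{eq:coeff}
\|g_{j,\alpha}\|_{C^k}\le C_{k,\alpha}e^{-a|\alpha|j}.
\end{equation}

All derivatives of $h$ on $H_j$ are $O(e^{-aj})$, which settles $\alpha=0$. At the sample points \eqref{eq:samples} the jets of $\hat D$ are bounded, so the formal extension of $h$ can be chosen there with derivatives $O(e^{-aj})$. Hence $g_{j,\alpha}=O(e^{-a|\alpha|j})$ at sample points.

The $1$-form parts of $g_{j+1,\alpha}$ and $g_{j,\alpha}$ differ by a polynomial in the jets of lower coefficients. This polynomial has uniformly smooth coefficients, and the multi-indices in each of its monomials add up to $\alpha$. The same holds for the function parts, if we count the $1$-form part of $g_{j,\alpha}$ as a lower coefficient. So \eqref{eq:coeff} follows by induction from Lemma \ref{lem:sample} for stable leaves.

Let $p$ range over a fixed ball, and truncate the series at a large order $K$. For large $j$ we obtain a graph $\cM_j$ in chart $j$. By \eqref{eq:coeff} it is a uniformly smooth function of the base point and of $e^{-aj}p$. So is $\cM_{j+1}$ when read in chart $j$, and the two have the same expansion in $p$ up to order $K$. They therefore differ by $O(e^{-Kaj})$ in $C^3$.

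Identify $\cM_j$ with $\cM_{j+1}$ along the fibres of chart $j$. Composing these identifications gives parametrizations $\Psi_i$ of $\cM_i$ by $\cM_j$, for $i\ge j$. For large $j$, the identifications and the transitions have derivatives of order at most four bounded independently of $K$. So in chart $j$,
\[
\|\Psi_{i+1}-\Psi_i\|_{C^3}\le C_Ke^{A(i-j)-Kai},
\]
with $A$ independent of $K$. Base points move by a summably small amount, so these maps are defined over a neighbourhood of $\overline B$. If $Ka>A$, the $\Psi_i$ converge in $C^3$. In every chart $j$ with $j$ large, the limit is a graph within $O(e^{-Kaj})$ of $\cM_j$ in $C^3$. The limit does not depend on the large integer $K$, and the limits for different balls of parameters are compatible.

In chart $j$ the limit is $C^1$ close to the zero section. So it meets the unstable plaque of each $y\in B$ once, transversally, at distance $O(e^{-aj})$ from $y$. The value of $h$ there is $h(y)+O(e^{-aj})$ for every $j$, and so equals $h(y)$. Keeping only these intersection points gives $\cM$ and (1).

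Consider a good point, corresponding to $y\in B$. Take large $j$ at which the jets of $\hat D$ up to a high order are bounded on the unstable ball about $y$. Choose forms $\theta$ with bounded jets which frame the annihilator of $\hat D$ along this ball. The identities \eqref{eq:ids} hold formally at $(y,0)$, since $y$ lies on two good leaves. By Taylor's formula they hold at our point, with their first derivatives, up to an error $O(e^{-(K-3)aj})$ in chart $j$. Returning to a fixed chart and a fixed $\theta$ costs a factor $O(e^{A'j})$, with $A'$ independent of $K$. For large $K$ this proves (3). It also proves (2), because good points are dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Call a point of $\cM$ \emph{regular} if $h|L_p$ is a submersion there. This is an open condition, and it holds where $p=0$. By Lemma \ref{lem:real}(2), $\mu$ is an immersion at regular points. Let $\cN$ be the set of regular points with $h=h(z)$. It is a manifold of dimension $k_s+k_u$, and good points are dense in it by the choice of $z$. At good points its tangent space is $D$. By continuity, its tangent space is everywhere the sum of a $k_s$-plane in $E^s$ and a $k_u$-plane in $E^u$.

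Take a smooth path from $z$ to $z'$ tangent to $D^u$, followed by any smooth path tangent to $D^s$. We claim that it lifts to $\cN$, starting at $(z,0)$. We treat the two pieces in turn. Write $c$ for the piece in question, and $L'$ for the good leaf containing it.

\emph{Lifting is an open condition.} Near a point of $\cN$ over $L'$, the preimage of the plaque of $L'$ is a submanifold $\Pi\subset\cN$ of dimension $k_u$ or $k_s$ respectively. In the unstable case this follows from Lemma \ref{lem:real}(1). In the stable case, enclose the plaque in a smooth submanifold of codimension $k_u$ transverse to $T\cN\cap E^u$. Its preimage is a $k_s$-dimensional graph over $T\cN\cap E^s$. By Peano's theorem, each radial segment in the base of this graph lifts to a curve in $\cN$ tangent to $E^s$. Such a curve stays in the plaque, so the whole graph maps into the plaque.

Good points are dense in $\Pi$. This is trivial in the unstable case. In the stable case unstable holonomy maps $\Pi$ injectively, hence openly, into the $D^s$-leaf of $z$. At good points $\mu(\Pi)$ is tangent to $D\cap TL'$. So $\mu(\Pi)$ is open in a leaf of that foliation, which proves openness. By continuity, the conclusion of Lemma \ref{lem:real}(3) also holds at every point of $\Pi$, for the germs $\hat D$ along $L'$.

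\emph{Lifting is a closed condition.} Suppose $c$ has been lifted on $[0,t_*)$. Let $e_i(t)\in T_{c(t)}\Sigma/D$ be the classes of vectors tangent to $L_{p(t)}$ and dual to the $dh_i$. They are parallel for the Bott connection of the foliation by fibres of $h$. By the last remark, they are then parallel along $c$ for the Bott connection of $\hat D$. This is a linear differential equation defined along all of $c$, so the $e_i$ extend continuously to $t_*$. By Lemma \ref{lem:real}(2) we have $\dot p_i=\omega(\dot c,e_i)$, so $p(t)$ converges.

The backward endpoint of $c(t)$ stays in $\{T=0\}$. Indeed, in the stable case we can close the lifted path to a rectangle in $\cM$, by first letting $p$ go to $0$ along an unstable leaf and then returning to $z$ along a plaque of $D^s$. The function $q$ is constant on this loop and $\cM$ is contractible, so the area is zero. Hence the lift converges to a point of $\cM$.

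For $t<t_*$ the kernel of $TL_{p(t)}\to T\Sigma/D$ has dimension $k_s$. At $t_*$ its dimension is at most $k_s$, because $TL_p\cap E^u=0$. So the rank is constant, and the $e_i(t)$ have bounded representatives in $TL_{p(t)}$. Their limits are dual to the $dh_i$, so the limit point is regular.

This proves the claim. Thus $T$ vanishes on the backward endpoints of the whole $D^s$-leaf of $z'$, which is the desired contradiction.
\end{proof}

\section{Proof of Theorem A}\label{sec:proof}

The main step is the following dichotomy.

\begin{thm}\label{thm:free}
Either $M$ is locally symmetric or the jets are free.
\end{thm}

Suppose that the jets are not free. We go through the four cases of Proposition \ref{prop:four}, using Lemma \ref{lem:hom}(3) to turn formal objects into almost smooth invariant ones. Observe that if $d=2$ and $T\Sigma$ has a smooth invariant complex structure, then $E^s$ and $E^u$ are complex lines. In that situation $M$ has constant curvature by Theorem \ref{thm:quoted}(2).

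\subsection*{The case of an isotropic distribution}

The flip interchanges the two summands of $\sigma$, so it carries $\fg_z$ to $\fg_{\iota z}$. Since $D$ is canonical, it is invariant under the flip. But the flip exchanges $E^s$ and $E^u$, and this contradicts Theorem \ref{thm:iso}.

\subsection*{The case of a splitting}

We need a lemma about invariant $2$-forms.

\begin{lem}\label{lem:trace}
Suppose $d\ge3$. Let $\Omega=\omega(A\cdot,\cdot)$ be a smooth, closed, non-degenerate invariant $2$-form on $\Sigma$. Then $\tr A\not\equiv0$.
\end{lem}

\begin{proof}
Suppose $\tr A\equiv0$, and regard $\Omega$ as a form on $SM$. By the Gysin sequence $\Omega=\pi^*\nu+d\beta$ for a closed form $\nu$ on $M$. We have $\Omega\wedge\omega^{d-1}=0$. Also $\lambda\wedge\pi^*\nu\wedge\omega^{d-1}=0$, since this form involves at most $d-1$ vertical differentials. Hence
\[
\int_{SM}\beta(X)\,\lambda\wedge\omega^d=\int_{SM}\beta\wedge\omega^d=\int_{SM}\lambda\wedge d\beta\wedge\omega^{d-1}=0.
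\]
Thus $f=\beta(X)+\beta(X)\circ\iota$ has mean zero. The Liouville measure is a weak limit of periodic measures \cite{Si}, so $f$ has arbitrarily small average on some closed geodesic. Add a small multiple of $\lambda$ to $\beta$, and the same multiple of $\omega$ to $\Omega$. We may then assume that this average is zero, with $\Omega$ still non-degenerate. Let $\gamma\in\Gamma$ correspond to this geodesic.

For $x\in\tM$ off the axis of $\gamma$, let $v_0(x)$ and $v_1(x)$ be the unit vectors pointing to the two ends of the axis. They make an angle $\vartheta(x)\in(0,\pi)$. Let $v_s(x)$, $0\le s\le1$, be the shorter great circle arc between them, and put
\[
\alpha=\int_0^1 i_{\partial_s}v^*\Omega\,ds.
\]
An invariant $2$-form vanishes on weak stable leaves, so $v_0^*\Omega=v_1^*\Omega=0$ and $\alpha$ is closed. It descends to the quotient by $\gamma$ of the complement of the axis. Since $d\ge3$, the first homology of this quotient is generated by a loop parallel to the closed geodesic. The period of $\alpha$ on this loop is, up to sign, the integral of $v_1^*\beta-v_0^*\beta$. Letting the loop tend to the geodesic, we find that it equals $\pm\int_\gamma f=0$. So $\alpha$ is exact on the quotient. Its restriction to the boundary of the tube of radius $\varrho$ about the geodesic therefore has a zero, for every $\varrho$.

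As $\varrho\to\infty$ we have $\vartheta\to0$, and $v_0$ tends to the inward normal of the tube. By uniform continuity of the weak stable bundle,
\[
\alpha(w)=\vartheta\bigl(\Omega(e,dv_0(w))+o(|w|)\bigr),
\]
where $e$ is a vertical unit vector. Now $E^s$ is Lagrangian for $\Omega$ and is uniformly transverse to the vertical. So the form $\Omega(e,dv_0(\cdot))$ has norm bounded below on $v_0^\perp$. Hence for large $\varrho$ the restriction of $\alpha$ has no zero, a contradiction.
\end{proof}

Let $P_i$ be the projections of the splitting in (b). The operator
\[
B\mapsto\sum_i\frac{\tr(BP_i)}{\rk P_i}P_i
\]
on $\operatorname{End}T\Sigma$ is real and invariant, so it is smooth by Lemma \ref{lem:tensor}. By continuity it is everywhere a projection, self-adjoint for the trace form, onto a commutative algebra. The trace form is then non-degenerate on this algebra, which is therefore semisimple. As $\Sigma$ is simply connected, the $P_i$ are smooth and globally defined. After passing to a finite cover of $M$, each is invariant. The forms $\omega(P_i\cdot,\cdot)$ are closed, because the image and kernel of $P_i$ are integrable and orthogonal.

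If some proper sum $P$ of the $P_i$ is real, put $A=P/\rk P-(1-P)/\rk(1-P)$. Otherwise there are just two conjugate projections, and we take the complex structure $A=\sqrt{-1}(P_1-P_2)$. For $d\ge3$ either choice contradicts Lemma \ref{lem:trace}. Let $d=2$. A real $P$ splits $E^u$ into line bundles. This is impossible, since over a sphere $S_x\tM\subset\Sigma$ we have $E^u\cong T\Sigma/E^s\cong TS^d$. So there is an invariant complex structure, and $M$ has constant curvature.

\subsection*{The case of a flat connection}

By Lemma \ref{lem:tensor} the connection is smooth. So there is a symplectic developing map $\Sigma\to\R^{2d}$, equivariant for an affine action of $\Gamma$. An element $\gamma\ne1$ fixes its axis, and we take the image of the axis as origin. The radial primitive of the symplectic form then pulls back to a $\gamma$-invariant primitive $\theta$ of $\omega$ on $\Sigma$. On $S\tM$ we have $\lambda-\theta=d\tau$ with $X\tau=1$, and $\tau\circ\gamma-\tau$ is constant. But this constant is the translation length of $\gamma$ on the axis, and its negative on the reversed axis. So this case does not occur.

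\subsection*{The case of a semisimple algebra}

Evaluation at $z$ is a linear form on $\mathfrak s=[\fg,\fg]$. Let $Z\in\mathfrak s$ be dual to it under the Killing form. The centralizer of $Z$ is $\fh\cap\mathfrak s$, and the moment map identifies the formal neighbourhood of $z$ with that of $Z$ in its adjoint orbit $Q$. By Lemma \ref{lem:hom}(2), this centralizer contains the generalized null space of $\operatorname{ad}$ of one of its elements. So it contains a Cartan subalgebra, and $Z$ is semisimple.

Thus $Q$ is a reductive homogeneous space. It carries its complete canonical connection, the Killing metric, and the invertible tensor $S=\operatorname{ad}Z$. These are preserved by $\fg$ and $G_z$. By Lemmas \ref{lem:hom} and \ref{lem:tensor} they define smooth invariant objects on $\Sigma$. The metric, $S$, the torsion and the curvature are all parallel.

Write $T\Sigma=V_-\oplus V_0\oplus V_+$ according to the sign of the real part of the eigenvalues of $S$. The bundles $V_\pm$ are isotropic and dual to each other. The bundles $V_\pm^\perp=V_\pm\oplus V_0$ come from parabolic subalgebras, so they are integrable.

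Suppose $V_\pm\ne0$. By Theorem \ref{thm:iso} we may assume that $V_-\subset E^s$ and $V_+\subset E^u$. Then $E^s\subset V_-^\perp$, so the leaves of $V_-^\perp$ are unions of stable leaves. They project to a $\Gamma$-invariant $C^0$ foliation of $\partial$ of codimension $\rk V_-$. By Theorem \ref{thm:quoted}(3) we have $\rk V_-=d$. So $E^s=V_-$ and $E^u=V_+$ are smooth, and $M$ is locally symmetric.

Suppose finally that $V_\pm=0$, so that $Z$ is elliptic. Then $S(-S^2)^{-1/2}$ is an invariant complex structure. It preserves $E^u$, so $d$ is even, and we may assume $d>2$. A connection with parallel torsion and curvature is analytic, and is locally determined by their values at a point. Since $\Sigma$ is simply connected and $Q$ is complete, there is a local isometry $\Sigma\to Q$ \cite[Chapter VI, \S\S6--7]{KN}.

The metric is invariant, so it vanishes on $E^u$ and has signature $(d,d)$. The elliptic orbit $Q$ is a vector bundle over the orbit of $Z$ under a maximal compact subgroup. The latter is a closed simply connected symplectic manifold whose dimension is the index $d$ of the metric. So $H^d(Q,\R)$ is spanned by a power of a class of degree two, and every map $S^d\to Q$ is zero on it. On the other hand, a maximal negative definite subbundle of $TQ$ pulls back over $S_x\tM$ to a bundle isomorphic to $E^u\cong TS^d$. Its Euler class is non-zero, a contradiction. This completes the proof of Theorem \ref{thm:free}.

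\subsection*{From jets to functionals}

Let $H$ be a horosphere and $\cK\subset H$ a compact smooth ball. We describe nearby hypersurfaces as normal graphs of functions $u\in C^\infty(\cK)$. Let $\cI$ be a real function on a $C^r$ neighbourhood of $0$ in $C^\infty(\cK)$. We call $\cI$ a \emph{smooth functional} if it is Lipschitz for the $C^r$ norm and if, for each $k$, it is of class $C^k$ for some $C^{k'}$ norm, with derivatives bounded on bounded sets.

\begin{prop}\label{prop:fun}
Suppose $M$ is not locally symmetric. For almost every $\xi$, the following holds for every horosphere $H$ centred at $\xi$. If a smooth functional $\cI$ vanishes on all small $u$ whose graphs lie in horospheres, then $d\cI(0)=0$.
\end{prop}

\begin{proof}
Let $v$ be a typical normal vector of $H$ pointing to $\xi$, and identify $H$ with $L^s_\xi$. We may assume that $\pi v\in\cK$.

The polynomial functions on $L^s_\xi$ form an algebra. Apply Lemma \ref{lem:approx} for stable leaves, with $s>b$, to the coordinates $y_i$ at a large time $t$ at which $C(\phi_tv)$ is below a fixed bound. The resulting polynomial functions embed $\cK$ in $\R^d$. By the Weierstrass theorem, polynomial functions are therefore dense in $C^r(\cK)$. So it suffices to prove that $d\cI(0)P=0$ when $P$ is polynomial, say with growth $e^{s_0t}$. Constants are annihilated, since hypersurfaces parallel to $H$ are horospheres.

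Fix $K\ge2$ with $Ka>4s_0$. For $\zeta$ in a fixed small neighbourhood of $0$ in $J_K$, consider the Lagrangian $L_\zeta$ in the chart at a large time $t$. The corresponding geodesics are normal to a family of parallel hypersurfaces. Over $\cK$, the one through $\pi v$ is the graph of a function $u_{t,\zeta}$. By the usual estimates for the graph transform with a parameter \cite{HPS}, these functions tend to $0$ as $t\to\infty$, and they are bounded in every $C^k$, jointly in $\zeta$ and the point, uniformly in $t$. So the functions $F_t(\zeta)=\cI(u_{t,\zeta})$ are bounded in every $C^k$.

At time $t$ the set $\cK$ has diameter $O(e^{-at})$. Over it, a stable plaque and its Taylor polynomial of degree $K$ differ by $O(e^{-Kat})$. Going back to time $0$ only contracts this distance. By interpolation, the corresponding functions on $\cK$ differ by $O(e^{-Kat/2})$ in $C^r$. Hence $F_t\circ Z_K=O(e^{-Kat/2})$.

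By Theorem \ref{thm:free} we have $Y_K=J_K$. Tangent vectors to $J_K$ at $0$ are $(K+1)$-jets of functions on $L^s_\xi$, modulo constants. So their exponents are less than $\chi=(K+2)b$. Apply \eqref{eq:dense} at the vector $\phi_tv$, with $at/(8b)$ in place of $t$ and with $s$ large. Along a sequence of times $t$ at which its constants are bounded, we obtain
\[
|dF_t(0)|=O(e^{-Kat/4}).
\]
Let $P_t$ be the Taylor polynomial of $P$ of degree $K+1$ at time $t$. Its coefficients are $O(e^{s_0t})$, and $P_t\to P$ in $C^r(\cK)$. Up to a sign and an additive constant, $P_t$ is the derivative of $u_{t,\zeta}$ in the direction of the jet of $P$. Therefore $d\cI(0)P_t=O(e^{(s_0-Ka/4)t})$, and $d\cI(0)P=0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose $M$ is not locally symmetric, and let $\Phi$ vanish on $\mathcal H^r_x\cap U$. Let $H$ be a horosphere through $x$ whose jet lies in $U$. Define $\cI(u)$ to be the value of $\Phi$ on the jet at $x$ of the hypersurface through $x$ parallel to the graph of $u$. This is a smooth functional which vanishes on horospheres, and the map from $u$ to the jet is a submersion at $0$. By Proposition \ref{prop:fun}, $d\Phi$ vanishes at the jet of almost every such $H$. By continuity it vanishes on $\mathcal H^r_x\cap U$. Applying this to the partial derivatives of $\Phi$ and repeating, we find that the Taylor series of $\Phi$ is zero at every point of $\mathcal H^r_x\cap U$. The converse was noted in the introduction.
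\end{proof}

\subsection*{Proof of Corollary B}

In case (1), let $\Phi$ be the $k$th mean curvature minus the given smooth function of the normal. In cases (2) and (3), the normals of a horosphere project to a dense subset of $SM$ \cite{Eb}, so by continuity every horosphere satisfies the same equation. In (2) take $\Phi=W$, whose Taylor series is nowhere zero. In (3), the Gauss equation shows that the second mean curvature is a smooth function of the normal, so (1) applies. In each case Theorem A gives the result. \qed

\subsection*{Proof of Theorem C}

Let $b_\xi$ be the Busemann function of $\xi$, normalized at a base point. Suppose first that $\tM$ is symmetric. For each $s\in\C$ the integral $\int fe^{sb_\xi}$ is real analytic in $\xi$ and vanishes on $O$. So the Helgason--Fourier transform of $f$ is zero, and this transform is injective on $C_c^\infty$ \cite{He}.

Otherwise choose $\xi\in O$ as in Proposition \ref{prop:fun}. For a horosphere $H$ centred at $\xi$, take $\cK$ containing $H\cap\operatorname{supp}f$ in its interior. Let $\cI(u)$ be the integral of $f$ over the graph of $u$. This is a smooth functional which vanishes on horospheres near $H$. Its first variation is
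\[
d\cI(0)u=\pm\int_H u\operatorname{div}(f\nabla b_\xi).
\]
Hence $\operatorname{div}(f\nabla b_\xi)=0$ on $\tM$. This is a homogeneous linear differential equation for $f$ along each geodesic ending at $\xi$. Since $f$ has compact support, $f=0$. \qed

\end{document}
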